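\documentclass[11pt]{article}
\usepackage[letterpaper,hmargin=1.1in,top=1in,bottom=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\titleformat{\paragraph}[runin]{\normalfont\itshape}{}{0em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\f}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\qq}[1]{[\![#1]\!]}
\newcommand{\avg}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
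\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Bulk universality for random regular graphs of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove bulk universality for the uniform random $d$-regular graph on $N$ vertices whenever $d\leq N/2$ tends to infinity, at any rate. Both the gaps at a fixed eigenvalue label and the correlation functions at a fixed energy are asymptotically those of the Gaussian Orthogonal Ensemble. Combined with the recent results for fixed degree, this gives bulk universality in the full range $3\leq d\leq N-4$.
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}
The bulk eigenvalues of a large random $d$-regular graph are expected to have the local statistics of the Gaussian Orthogonal Ensemble (GOE) as soon as $d\geq3$; see \cite{JMRR} for numerical evidence. This is known in three ranges of the degree. For $N^\alpha\leq d\leq N^{2/3-\alpha}$, Bauerschmidt, Huang, Knowles and Yau \cite{BHKY} proved universality of the gaps and of the energy-averaged correlation functions, and the average was removed by Landon, Sosoe and Yau \cite{LSY}. For $(\log N)^{24}\ll d\leq N^{1/2}$, Bourgade and Huang \cite{BH} proved convergence in law of the eigenvalue process at a fixed energy. For fixed $d\geq3$, convergence in law was proved in a preprint of OpenAI \cite{OAI} and by He, Huang and Wang \cite{HHW}, who also treated gaps and correlation functions.

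These results leave out the unbounded degrees up to order $(\log N)^{24}$, and the dense graphs with $d\geq N^{2/3-o(1)}$. For gaps at a fixed label they leave out all of $1\ll d\leq N^{o(1)}$ as well. In this paper we give one proof that covers every sequence of degrees with $d\to\infty$ and $d\leq N/2$, and hence all the remaining cases.

\subsection{Main results}
Let $A$ be the adjacency matrix of a uniformly chosen simple $d$-regular graph (RRG) on $N$ vertices, where $Nd$ is even and $3\leq d\leq N/2$. Set
\[
q:=\sqrt{(d-1)(1-d/N)}\,,\qquad \f e:=N^{-1/2}(1,\dots,1)^*\,,
\]
and let $\lambda_1\geq\dots\geq\lambda_{N-1}$ be the eigenvalues of $A/q$ on $\f e^\perp$. Let $\mu_1\geq\dots\geq\mu_N$ be the eigenvalues of an $N\times N$ GOE matrix with off-diagonal variance $1/N$. The semicircle and Kesten--McKay densities are
\[
\varrho(x):=\frac1{2\pi}\sqrt{[4-x^2]_+}\,,\qquad \varrho_d(x):=\Bigl(1+\frac1{d-1}-\frac{x^2}d\Bigr)^{-1}\varrho(x)\,,
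\]
and their quantiles are given by $\int_{\gamma_\ell}^2\varrho=\int_{\gamma_{d,\ell}}^2\varrho_d=\ell/N$.

\begin{theorem}\label{thm:gap}
Fix $\kappa>0$, $k\in\N$ and $\phi\in C_c^\infty(\R^k)$. Then
\begin{equation}\label{e:gap}
\E_{\rm RRG}\,\phi\Bigl(\bigl(N\varrho_d(\gamma_{d,\ell})(\lambda_\ell-\lambda_{\ell+j})\bigr)_{j=1}^k\Bigr)-\E_{\rm GOE}\,\phi\Bigl(\bigl(N\varrho(\gamma_\ell)(\mu_\ell-\mu_{\ell+j})\bigr)_{j=1}^k\Bigr)\longrightarrow0
\end{equation}
as $N\to\infty$, uniformly in $3\leq d\leq N/2$ and $\ell\in\qq{\kappa N,(1-\kappa)N}$.
\end{theorem}

\begin{theorem}\label{thm:corr}
Fix $E\in(-2,2)$, $k\in\N$ and $\phi\in C_c(\R^k)$. Then, with sums over distinct indices,
\[
\E_{\rm RRG}\sum_{a_1,\dots,a_k}\phi\Bigl(\bigl(N\varrho_d(E)(\lambda_{a_j}-E)\bigr)_{j=1}^k\Bigr)-\E_{\rm GOE}\sum_{a_1,\dots,a_k}\phi\Bigl(\bigl(N\varrho(E)(\mu_{a_j}-E)\bigr)_{j=1}^k\Bigr)\longrightarrow0
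\]
as $N\to\infty$, uniformly in $3\leq d\leq N/2$.
\end{theorem}

The complement of the graph is a uniform $(N-1-d)$-regular graph whose adjacency matrix acts on $\f e^\perp$ as $-1-A$. After an affine change of variables, the theorems therefore cover all $3\leq d\leq N-4$. This range is optimal: for $d\leq1$ there are at most two distinct eigenvalues, and for $d=2$ every eigenvalue of $A$ in $(-2,2)$ has even multiplicity.

By passing to subsequences, one may assume that $d$ is constant or that $d\to\infty$. The first case is \cite[Theorem 1.1]{HHW}, which we quote and do not reprove. Our contribution is the second case, whose proof does not use \cite{BH,HHW,OAI}.

When $d$ grows slowly, no factor of $\log N$ may be lost, and no union bound over vertices or energies is available. We therefore use $d$ as the only large parameter. The proof has three parts.

First, we prove a local law down to the scale $1/N$ that loses only factors of $d^\varepsilon$. Above the scale $d^{100}/N$ we use a cavity recursion for $2\times2$ blocks of the Green's function. Below it we use an approximate Gaussian integration by parts, which is derived from switchings and holds up to $d=N/2$.

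Second, the convergence results for Dyson Brownian motion \cite{LY,LSY} require times $t\geq N^{-1+\delta}$, whereas the comparison with the graph works only for $t\leq d^c/N$. We resolve this by running Dyson Brownian motion on a window of about $d^c$ eigenvalues. For a matrix of this dimension the available time is long enough. No level repulsion estimate for the graph is needed.

Third, the eigenvalue with a given label may fluctuate over many such windows. We therefore prove all estimates for a class of tilted laws on graphs, which allows us to pin a label near an energy.

\subsection{Further related results}
Several of our tools come from earlier work. The comparison of switchings with Dyson Brownian motion is due to \cite{BHKY}, as is the use of a second switching to replace $A_{ij}$ by its mean. Switchings were used as a discrete integration by parts in \cite{BHKY2} and, for dense graphs, in \cite{He}; both papers prove edge universality. That an identity of this kind, with an error that merely tends to zero, determines the bulk statistics is a central point of \cite{BH}. Local laws for regular graphs were obtained by local resampling in \cite{BKY,BHY,HY}, and Section~\ref{sec:cavity} is a variant of that idea. Our use of the Siegel half-space is in the spirit of \cite{FHS}. In Section~\ref{sec:local} we bootstrap moments as in \cite{CMS}, use recursive moment estimates as in \cite{HKR,LS}, and bound moments on the microscopic scale as in \cite{BMP}. An integration over translations also appears in the treatment of a fixed label in \cite{HHW}.

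For edge universality at fixed degree we refer to \cite{HMY}, and for bulk universality of Erd\H os--R\'enyi graphs of polylogarithmic degree to \cite{HK}.

\paragraph{Notation}
We write $\qq{a,b}:=[a,b]\cap\Z$ and $z=E+\ii\eta$. The function $m(z)$ is the Stieltjes transform of $\varrho$; it satisfies $1+zm+m^2=0$ and $|m|\leq1$. We always assume $|E|\leq2-\kappa$ for an arbitrary fixed $\kappa>0$. Then $|1-m^2|\geq c$ for all $\eta>0$, and $\im m\geq c$ for $\eta\leq1$. Constants $c,C$ may depend on $\kappa$, on test functions and on fixed exponents, but never on $N$ or $d$. Unless stated otherwise $d$ is large, and $o(1)$ refers to $d\to\infty$. For a matrix, $\|\cdot\|$ is the operator norm and $|\cdot|$ the Hilbert--Schmidt norm. For a random variable, $\|\cdot\|_r$ is the $L^r$-norm.

\section{Strategy of proof}\label{sec:strategy}

Let $\mc M$ be the space of real symmetric $N\times N$ matrices that annihilate $\f e$, and let $P:=1-\f e\f e^*$. We set
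\[
H:=q^{-1}(A-d\,\f e\f e^*)\in\mc M\,,\qquad G(z):=P(H-z)^{-1}P\,,\qquad s(z):=N^{-1}\tr G(z)\,.
\]
We also regard $G$, $s$ and the eigenvalues $\lambda_a$ as functions on $\mc M$.

\subsection{Admissible laws}
\begin{definition}
A law $\P$ on the simple $d$-regular graphs on $\qq{1,N}$ is \emph{admissible} if it is proportional to a weight $w>0$ that is invariant under relabelling of the vertices and satisfies
\[
|\log w(A)-\log w(A')|\leq d^{-3}\rank(A-A')\qquad\text{for all }A,A'\,.
\]
\end{definition}

From now on $\P$ is an admissible law. All estimates are uniform in this law, in $N\geq2d$, and in energies, scales and indices.

\begin{definition}
An event holds with \emph{high probability} if, for each $K$, it fails with probability at most $d^{-K}$ once $d\geq d_0(K)$. For deterministic $Y$ we write $X\prec Y$ or $X=O_\prec(Y)$ if $\|X\|_r\leq d^\varepsilon Y$ for all $r\geq1$, $\varepsilon>0$ and $d\geq d_0(r,\varepsilon)$.
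\end{definition}

Maxima over all vertices are replaced by maxima over a small random sample. Fix a vertex $i$. Given $A$, choose independently a uniform neighbour of $i$ and three uniform directed edges. Let $S$ be the list of the eight vertices so obtained, including $i$, and let $\avg{\cdot}$ denote expectation over $S$ given $A$. We define
\[
\Gamma(z):=1+|s(z)|+\max_{x,y\in S}|G_{xy}(z)|\,,\qquad \Xi:=1+\frac{\|qH\|^2}{\sqrt{dN}}\,.
\]

\subsection{Integration by parts and local law}
Let $(\f e_a)$ be the standard basis and $\Delta_{ab}:=\f e_a\f e_b^*+\f e_b\f e_a^*$. As in \cite{BHKY}, a switching is encoded by the matrix
\[
\xi_{ab}^{uv}:=\Delta_{ab}+\Delta_{uv}-\Delta_{au}-\Delta_{bv}=(\f e_a-\f e_v)(\f e_b-\f e_u)^*+(\f e_b-\f e_u)(\f e_a-\f e_v)^*\in\mc M\,,
\]
which has rank at most two. Let $\mc X_S:=\{\xi_{ab}^{uv}:a,b,u,v\in S\}$. We write $\partial_X$ for the derivative in the direction $X\in\mc M$, and $\partial_{ij}:=\partial_{P\Delta_{ij}P}$.

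\begin{proposition}\label{prop:ibp}
We have $\Xi\prec1$. Moreover, let $F_1,\dots,F_N$ be $C^2$ functions on an open set $\mc U\subset\mc M$; outside $\mc U$, these functions and their derivatives are defined to be zero. Let $\Theta\geq0$ be a function of $(A,S)$. Suppose that the following hold for some constant $C_1$.
\begin{enumerate}
\item[(a)] $\E\max_{j\in S,X\in\mc X_S}(|F_j(H)|+|\partial_XF_j(H)|)^2\leq d^{C_1}$.
\item[(b)] With high probability, for all $j\in S$, $X,X_1,X_2\in\mc X_S$ and $t\in[0,1]$, the matrix $H':=H-tX/q$ lies in $\mc U$ and
\[
|F_j(H')|+|\partial_{X_1}F_j(H')|+|\partial_{X_1}\partial_{X_2}F_j(H')|\leq\Theta\leq d^{C_1}\,.
\]
\end{enumerate}
Then for every fixed $K$,
\begin{equation}\label{e:ibp}
\sum_j\E[H_{ij}F_j]=\frac1N\sum_j\E[\partial_{ij}F_j]+O\Bigl(d^{-1/2}\,\E\bigl[\Xi\avg{\Theta^2}^{1/2}\bigr]+d^{-K}\Bigr)\,.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:local}
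For $1\leq N\eta\leq N\wedge d^{100}$ we have
\[
\Gamma(z)\prec1\,,\qquad s(z)-m(z)\prec\Bigl(\frac1{N\eta}+\frac1q\Bigr)^{1/3}\,.
\]
Moreover, $\|s(E+\ii/N)\|_r\leq C_r$ for every $r$ and $d\geq d_0(r)$.
\end{proposition}

\subsection{Equilibrium in a window}
Fix $E$, and abbreviate $\varrho\equiv\varrho(E)$ and $x_a:=N(\lambda_a-E)$. Set
\[
\sigma:=1/100\,,\qquad n:=\lfloor d^{c_1}\rfloor\,,
\]
where $c_1\in(0,\sigma]$ is an absolute constant chosen in Section~\ref{sec:end}. Let $\mc U_E$ be the interior of the set of matrices in $\mc M$ that satisfy
\begin{gather}
\bigl|\#\{a:x_a\in I\}-\varrho|I|\bigr|\leq n^\sigma(1+|I|)^{3/4}\qquad\text{for all intervals }I\subset[-n^2,n^2]\,,\label{e:R1}\\
\Bigl|\sum_a\frac1{x_a-\ii n}-m(E+\ii0)\Bigr|\leq n^{-1/4}\,.\label{e:R2}
\end{gather}
If $h$ is piecewise $C^1$ and supported in $[-n^2,n^2]$, and $|u|\leq n^2$, then \eqref{e:R1} and summation by parts give
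\begin{equation}\label{e:sbp}
\Bigl|\sum_ah(x_a)-\varrho\int h\Bigr|\leq Cn^\sigma\int(1+|x-u|)^{3/4}\,|\dd h(x)|\,.
\end{equation}

\begin{lemma}\label{lem:regular}
With high probability, $\mc U_E$ contains every $H'\in\mc M$ with $\rank(H'-H)\leq2$.
\end{lemma}

Choose a smooth, odd, nondecreasing $\psi_0$ with $\psi_0(x)=x$ on $[0,\frac12]$ and $\psi_0=1$ on $[1,\infty)$. Set $\psi(x):=n\psi_0(x/n)$, and define the smoothed counting function
\[
\mc N(E):=\frac12\sum_a\Bigl(1+\frac{\psi(x_a)}n\Bigr)\,.
\]
It is nonincreasing in $E$. By interlacing, a perturbation of $H$ of rank $r$ changes it by at most $r$. Choose $0\leq\chi\in C_c^\infty((-1,1))$ with $\int\chi=1$, and for $\ell\in\Z$ set
\[
\chi_\ell:=\chi\Bigl(\frac{\mc N(E)-\ell}{\sqrt n}\Bigr)\,,\qquad\Omega_\ell:=\bigl\{|\mc N(E)-\ell|<2\sqrt n\bigr\}\,.
\]
We consider two kinds of observables,
\begin{equation}\label{e:obs}
\Upsilon=\phi\Bigl(\bigl(\varrho\,(x_\ell-x_{\ell+j})\bigr)_{j=1}^k\Bigr)\qquad\text{and}\qquad\Upsilon=\exp\Bigl(-\sum_ah_0(\varrho x_a)^{100}\Bigr)\,,
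\end{equation}
where $\phi$ and $h_0$ are fixed real smooth functions of compact support. In the first case $\ell$ is a bulk label, and in the second $\ell\in\Z$ is arbitrary.

Let $\overline\Upsilon$ be the limiting GOE value of $\Upsilon$, in the following sense. The rescaled GOE eigenvalues near a bulk energy converge, in law and with all correlation functions, to the $\mathrm{Sine}_1$ process of unit intensity \cite{Mehta}. This process is translation invariant and determined by its correlation functions. For the second observable, $\overline\Upsilon$ is its Laplace functional at $h_0^{100}$. For the first, $\overline\Upsilon$ is the limit of the GOE expectation in \eqref{e:gap}. This limit exists uniformly over bulk labels: the expectation is asymptotically independent of the label \cite[Theorem 2.2]{EY}, and its average over labels converges to the corresponding Palm expectation of $\mathrm{Sine}_1$.

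\begin{proposition}\label{prop:window}
For both observables in \eqref{e:obs},
\[
\bigl|\E[\chi_\ell(\Upsilon-\overline\Upsilon)]\bigr|\leq o(1)\,\P(\Omega_\ell)+d^{-10}\,.
\]
\end{proposition}

Proposition~\ref{prop:ibp} is proved in Section~\ref{sec:switch}, and Proposition~\ref{prop:local} in Sections~\ref{sec:cavity}--\ref{sec:local}. Lemma~\ref{lem:regular} and Proposition~\ref{prop:window} are proved in Section~\ref{sec:dbm}.

\subsection{Proof of Theorems~\ref{thm:gap}--\ref{thm:corr}}
For constant $d$, both theorems are \cite[Theorem 1.1]{HHW}. That result is stated for $A$ itself and counts the trivial eigenvalue. Passing to our conventions shifts labels by one, and changes microscopic coordinates by an affine map that converges to a translation. Neither affects the limits.

Let now $d\to\infty$. We may then replace $\varrho_d$ and $\gamma_{d,\ell}$ by $\varrho$ and $\gamma_\ell$. Write $\P_0,\E_0$ for the uniform law. For each $\ell$ and $E$, the weight
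\[
w_\ell:=\exp\Bigl(-d^{-3}\bigl[|\mc N(E)-\ell|-2\sqrt n\bigr]_+\Bigr)
\]
defines an admissible law, and $w_\ell=1$ on $\Omega_\ell$. We apply Proposition~\ref{prop:window} and Lemma~\ref{lem:regular} to this law and multiply by $\E_0w_\ell$. This gives
\begin{align}
\bigl|\E_0[\chi_\ell(\Upsilon-\overline\Upsilon)]\bigr|&\leq o(1)\,\P_0(\Omega_\ell)+d^{-10}\,\E_0w_\ell\,,\label{e:tilt1}\\
\E_0[w_\ell\f1(H\notin\mc U_E)]&\leq d^{-10}\,\E_0w_\ell\,.\label{e:tilt2}
\end{align}
One theorem follows by summing over $\ell$, and the other by integrating over $E$.

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
For every graph we have $\sum_\ell\chi_\ell=\sqrt n+O(1)$, $\sum_\ell\f1(\Omega_\ell)\leq5\sqrt n$ and $\sum_\ell w_\ell\leq Cd^3$. Summing \eqref{e:tilt1} over $\ell\in\Z$ thus gives $\E_0\Upsilon\to\overline\Upsilon$ for the second observable. The number of $x_a$ in a fixed bounded interval is at most $C\im s(E+\ii/N)$, so all its moments are bounded by Proposition~\ref{prop:local}. Every nonnegative function in $C_c(\R)$ is a uniform limit of functions $h_0^{100}$ supported in a common compact set. Hence $\sum_a\delta_{\varrho x_a}$ converges in law to $\mathrm{Sine}_1$. By the moment bounds, its correlation functions converge too.
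\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Fix $\varepsilon\in(0,\kappa)$. All integrals below are over $E\in[\gamma_\ell-\varepsilon,\gamma_\ell+\varepsilon]\subset[-2+\kappa,2-\kappa]$. Since $\mc N$ is monotone, for every graph
\begin{equation}\label{e:changevar}
\int|\mc N'|w_\ell\leq Cd^3\,,\qquad\int|\mc N'|\f1(\Omega_\ell)\leq4\sqrt n\,,\qquad\int|\mc N'|\chi_\ell\leq\sqrt n\,.
\end{equation}
We have $|\mc N'|=\frac N{2n}\sum_a\psi'(x_a)$. On $\mc U_E$ this equals $N(\varrho(E)+o(1))$, by \eqref{e:sbp}. By \eqref{e:tilt2} we get $N\E_0w_\ell\leq C\E_0[|\mc N'|w_\ell]$. Hence \eqref{e:tilt2}--\eqref{e:changevar} yield
\[
N\int\E_0w_\ell\leq Cd^3\,,\qquad N\int\P_0(\Omega_\ell)\leq C\sqrt n\,.
\]
Under the tilted law, $|\mc N'|\leq CN\im s(E+\ii n/N)\prec N$. Using Cauchy--Schwarz on the event $H\notin\mc U_E$, we find
\[
\E_0\Bigl[\chi_\ell\,\bigl||\mc N'|-N\varrho(E)\bigr|\Bigr]\leq o(N)\,\P_0(\Omega_\ell)+d^{-4}N\,\E_0w_\ell\,.
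\]
Integrating \eqref{e:tilt1} against $N\varrho(E)\,\dd E$, for the first observable, therefore gives
\[
\E_0\int|\mc N'|\,\chi_\ell\,(\Upsilon-\overline\Upsilon)\,\dd E=o(\sqrt n)\,.
\]
Here $\Upsilon$ depends on $E$ only through $\varrho(E)$, and differs by $O(\varepsilon)$ from its value at $E=\gamma_\ell$. For $d\to\infty$ and $d\leq N/2$, the empirical measure of the $\lambda_a$ converges in probability to the semicircle law \cite{TVW}. So the last inequality in \eqref{e:changevar} is an equality with probability $1-o(1)$. We conclude that $\E_0\Upsilon=\overline\Upsilon+O(\varepsilon)+o(1)$ at $E=\gamma_\ell$, and $\varepsilon$ was arbitrary.
\end{proof}

\section{Switchings and integration by parts}\label{sec:switch}

In this section we prove Proposition~\ref{prop:ibp}. Set $p:=d/N$, $\bar d:=N-1-d$ and $B:=qH$, so that $B_{ab}=A_{ab}-p$.

We first check that $\Xi\prec1$. For $d\leq N^{1/3}$, the bound $\|B\|\leq d$ gives $\Xi\leq2$. For $d>N^{1/3}$, the density of an admissible law with respect to the uniform law is at most $\mathrm e$. The claim then follows from \cite[Theorem A]{TY}: for $N^{1/3}\leq d\leq N/2$ and any $K$, under the uniform law $\|B\|\leq C_K\sqrt d$ with probability at least $1-N^{-K}$ for large $N$.

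\subsection{The switching identity}
Let $\bar A_{ab}:=1-\delta_{ab}-A_{ab}$ and
\[
I_{ab}^{uv}:=A_{ab}A_{uv}\bar A_{au}\bar A_{bv}\,.
\]
If $I_{ab}^{uv}=1$, then the four vertices are distinct and $A-\xi_{ab}^{uv}$ is a simple $d$-regular graph. In that case $\rho_{ab}^{uv}:=w(A-\xi_{ab}^{uv})/w(A)=1+O(d^{-3})$.

\begin{lemma}\label{lem:switch}
For any vertex $a$ and any functions $\Phi_1,\dots,\Phi_N$ of the graph,
\begin{multline*}
\sum_b\E[B_{ab}\Phi_b]+p\,\E\Phi_a=\frac1{d\bar d}\sum_{b,u,v}\E\Bigl[I_{ab}^{uv}\bigl(\Phi_b(A)-\rho_{ab}^{uv}\Phi_b(A-\xi_{ab}^{uv})\bigr)\Bigr]\\
+O\biggl(\E\Bigl[\Xi\Bigl(\frac1N\sum_b|\Phi_b|^2\Bigr)^{1/2}\Bigr]\biggr)\,.
\end{multline*}
\end{lemma}

\begin{proof}
The map $A\mapsto A-\xi_{ab}^{uv}$ is a bijection from $\{I_{ab}^{uv}=1\}$ to $\{I_{au}^{bv}=1\}$. The first term on the right-hand side is therefore $\sum_b\E[K_{ab}\Phi_b]$, where
\[
d\bar d\,K_{ab}:=\sum_{u,v}(I_{ab}^{uv}-I_{au}^{bv})=A_{ab}(\bar AA\bar A)_{ab}-\bar A_{ab}(A\bar AA)_{ab}\,.
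\]
We insert $A=d\,\f e\f e^*+B$ and $\bar A=\bar d\,\f e\f e^*-P-B$ in the two matrix products. This gives $K_{ab}=B_{ab}+p\delta_{ab}+\mc E_{ab}$, where $\mc E_{aa}=0$ and
\[
\mc E_{ab}=-\frac{A_{ab}}N+\frac{(B^2+B^3)_{ab}+A_{ab}(B+B^2)_{ab}}{d\bar d}\qquad(a\neq b)\,.
\]
Since $\|B\f e_a\|^2\leq d$ and $\bar d\geq N/3$, we have $\sum_b\mc E_{ab}^2\leq C\Xi^2/N$. The claim follows by Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ibp}}
Set $Y_{jkl}:=\partial_{\xi_{ij}^{kl}}F_j$. Since $N^{-2}\sum_{k,l}\xi_{ij}^{kl}=P\Delta_{ij}P$, the main term in \eqref{e:ibp} is $N^{-3}\sum_{j,k,l}\E Y_{jkl}$.

\paragraph{Step 1: truncation}
Regard $F_j$ and $Y_{jkl}$ as functions of the graph, and replace each by zero where its modulus exceeds $M:=d^{K+C_1+1}$. By (a) and $|H_{ij}|\leq(A_{ij}+p)/q$, this changes the two sums in \eqref{e:ibp} by $O(d^{-K})$. Let $\Theta':=\Theta$ on the event in (b), and $\Theta':=3q^2M$ off it. By Taylor's theorem, the truncated functions always satisfy
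\begin{equation}\label{e:taylor}
\bigl|F_j(A)-F_j(A-\xi_{ij}^{kl})-q^{-1}Y_{jkl}(A)\bigr|\leq\frac{\Theta'}{q^2}\,,\qquad|Y_{jkl}(A)-Y_{jkl}(A-\xi)|\leq\frac{\Theta'}q
\end{equation}
for $j,k,l\in S$ and $\xi\in\mc X_S$, whenever the arguments are simple regular graphs. All values of $F$ and $Y$ in \eqref{e:taylor} are bounded by $\Theta'$. The event in (b) has high probability and $\Xi\prec1$. So it suffices to prove \eqref{e:ibp} with the error $O(\mc R)$, where
\[
\mc R:=d^{-1/2}\,\E\bigl[\Xi\avg{\Theta'^2}^{1/2}\bigr]\,.
\]
Each average below involves at most one uniform neighbour of $i$, and at most three further independent objects, each a uniform vertex or a uniform directed edge. An endpoint of a uniform edge is a uniform vertex, so all these averages can be realized inside $S$.

\paragraph{Step 2: the first switching}
Apply Lemma~\ref{lem:switch} with $a=i$ and $\Phi_j=F_j/q$. The weights $(qd\bar d)^{-1}I_{ij}^{kl}$ are bounded by $Cq$ times the law of a uniform neighbour $j$ of $i$ and a uniform edge $kl$. Moreover, $q^2d\bar d=(1+O(1/d))N^3p^2(1-p)^2$. By \eqref{e:taylor},
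\begin{equation}\label{e:four}
\sum_j\E[H_{ij}F_j]=\frac1{N^3}\sum_{j,k,l}\E\Bigl[\frac{A_{ij}}p\,\frac{A_{kl}}p\,\frac{\bar A_{ik}}{1-p}\,\frac{\bar A_{jl}}{1-p}\,Y_{jkl}\Bigr]+O(\mc R)\,.
\end{equation}

\paragraph{Step 3: the second switching}
We replace the four fractions in \eqref{e:four} by $1$, from left to right. Let $(a,b)$ be $(i,j)$, $(k,l)$, $(i,k)$, $(j,l)$ in turn. Let $\Phi_b$ be the product of $Y_{jkl}$ and the fractions to the right of the current one, averaged over the summation indices other than $a,b$. We have
\[
\frac{A_{ab}}p-1=\frac{B_{ab}}p\,,\qquad\frac{\bar A_{ab}}{1-p}-1=-\frac{B_{ab}+\delta_{ab}}{1-p}\,.
\]
So the cost of the replacement is at most $d^{-1}|\sum_b\E[B_{ab}\Phi_b]|+2N^{-1}\E|\Phi_a|$. Here and below, a uniform average over $a$ is understood in the second and fourth cases.

We have $N^{-1}|\Phi_a|^2\leq N^{-1}\sum_b|\Phi_b|^2\leq C\avg{\Theta'^2}$. By Lemma~\ref{lem:switch}, the cost is therefore $O(\mc R)$ plus at most
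\begin{equation}\label{e:cost}
3\,\E\Bigl[I_{ab}^{uv}\bigl|\Phi_b(A)-\rho_{ab}^{uv}\Phi_b(A-\xi_{ab}^{uv})\bigr|\Bigr]\,,
\end{equation}
where $b$ is a uniform neighbour of $a$ and $uv$ is an independent uniform edge.

Call the two indices among $i,j,k,l$ other than $a,b$ the spectators. Each fraction in $\Phi_b$ contains a spectator. If no spectator lies in $\{a,b,u,v\}$, then the switching changes none of these fractions, and by \eqref{e:taylor} such terms contribute $O(q^{-1}\E\Theta')$ to \eqref{e:cost}. Given $A$, a spectator lies in $\{a,b,u,v\}$ with probability $O(1/N)$; in the first case this refers to $kl$ being a uniform edge of $A$. By Cauchy--Schwarz these terms contribute $O(N^{-1/2}\E\avg{\Theta'^2}^{1/2})$. Finally, in the first case the switching creates four directed edges $kl$, with endpoints in $\{a,b,u,v\}$, and they contribute $O(\E\Theta'/(Nd))$. Thus \eqref{e:cost} is $O(\mc R)$, and the proof is complete.\qed

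\section{The Green's function on large scales}\label{sec:cavity}

This section provides the initial estimate for the proof of the local law.

\begin{proposition}\label{prop:large}
If $d^{100}\leq N$ and $\eta=d^{100}/N$, then $\Gamma(z)\prec1$.
\end{proposition}

Throughout the section we assume
\[
0<\eta\leq N\,,\qquad L:=N(\eta\wedge1)\geq d^{50}\,,\qquad\text{and set}\quad\tau:=L^{-1/4}\,.
\]
We allow multigraphs, with a loop counted as $2$ on the diagonal, and work with the resolvent $\mc G:=(A/\sqrt{d-1}-z)^{-1}$. Subscripts $U$ and $UU'$ denote its $U\times U$ and $U\times U'$ blocks.

The Ward identity $\mc G\mc G^*=\eta^{-1}\im\mc G$ gives $\eta|\partial_\eta\mc G_{xy}|\leq(\im\mc G_{xx}\im\mc G_{yy})^{1/2}$. Hence, for any vertex set $U$, any $x,y\in U$ and $\eta'\geq\eta$,
\begin{align}
|\mc G_{xy}(E+\ii\eta)|&\leq\frac{\eta'}\eta\max_{u,v\in U}|\mc G_{uv}(E+\ii\eta')|\,,\label{e:mono}\\
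|\mc G_{xy}(E+\ii\eta)|&\leq|\mc G_{xy}(E+\ii\eta')|+\int_\eta^{\eta'}\max_{u\in U}|\mc G_{uu}(E+\ii t)|\,\frac{\dd t}t\,.\label{e:log}
\end{align}
Both bounds also hold for $G$, and the analogue of \eqref{e:mono} holds for $s$.

Let $\mathfrak H$ be the convex set of complex symmetric matrices of a given size with positive definite imaginary part. For real symmetric $V$, the map $\mathsf T(X):=(X^{-1}-V)^{-1}$ is a holomorphic self-map of $\mathfrak H$, and
\begin{equation}\label{e:T}
\mathsf T(X)-\mathsf T(X')=(1+\mathsf T(X')V)(X-X')(1+V\mathsf T(X))\,.
\end{equation}
If $V$ is supported on $U\times U$, then subtracting $V$ from $A/\sqrt{d-1}$ turns $\mc G_U$ into $\mathsf T(\mc G_U)$.

\subsection{Control parameters}
Let $\vec E(A)$ be the set of pairs $e=(a,b)$ with $a\neq b$ and $A_{ab}\geq1$. For such $e$, let $Z_e$ be the $2\times2$ block at $(a,b)$ of the resolvent of the graph $A-\Delta_{ab}$. Define
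\[
\varphi(Z):=|Z-m|^2\wedge d^2\,,\qquad\theta(Z):=\Bigl(1\wedge\bigl[2-|Z-m|/d\bigr]_+\Bigr)(Z-m)\,.
\]
Let $\Lambda(A)$ and $\mu(A)$ be the averages of $\varphi(Z_e)$ and $\theta(Z_e)$ over $e\in\vec E(A)$. Then $|\theta|^2\leq\varphi$ and $|\mu|^2\leq\Lambda\leq d^2$.

\begin{lemma}\label{lem:stab}
Let $A$ be a simple $d$-regular graph, and let $A'$ be a multigraph with degrees at most $d$ that differs from $A$ in $O(d)$ entries. Then $|\Lambda(A)-\Lambda(A')|+|\mu(A)-\mu(A')|\leq Cd^3/L$.
\end{lemma}

\begin{proof}
We have $Z_e=\mathsf T(\mc G_e)$ with $\|V\|=(d-1)^{-1/2}$. The functions $\varphi$ and $\theta$ are constant on $\{|Z-m|\geq2d\}$. By \eqref{e:T} and convexity, $\varphi\circ\mathsf T$ and $\theta\circ\mathsf T$ are therefore $Cd^2$-Lipschitz on $\mathfrak H$.

The matrix $\mc G-\mc G'$ has rank $O(d)$, and hence trace norm $O(d/\eta)$. For unit vectors $\f u,\f v$, the sums of $|u_av_b|$ and of $|u_av_a|$ over $(a,b)\in\vec E(A)$ are at most $d$. By the singular value decomposition, the average of $|\mc G_e-\mc G_e'|$ over $\vec E(A)$ is thus $O(d/L)$. The $O(d)$ edges that are not common to both graphs, and the change of normalization, contribute $O(d^2/N)$.
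\end{proof}

\subsection{The cavity graph}
Call a law \emph{slowly varying} if the logarithm of its weight changes by at most $13d^{-2}$ between graphs that differ in at most $12d$ entries. Admissible laws have this property.

Sample $A$ from a slowly varying law, and then a uniform directed edge $(o,o')$. List the other neighbours of $o$ as $a_1,\dots,a_{d-1}$ and those of $o'$ as $b_1,\dots,b_{d-1}$, in independent uniform orders, and set $e_\alpha:=(a_\alpha,b_\alpha)$. The \emph{cavity graph} $A^-$ is obtained by deleting all edges at $o$ and $o'$ and adding $\sum_\alpha\Delta_{a_\alpha b_\alpha}$. It is a $d$-regular multigraph on the other $N-2$ vertices. We write $\Lambda^-:=\Lambda(A^-)$ and $\mu^-:=\mu(A^-)$.

Let $J_0$ be the set of $\alpha$ such that at least one of $a_\alpha b_\alpha$, $a_\alpha o'$, $b_\alpha o$ is an edge of $A$. Let $\mc F$ be the $\sigma$-algebra generated by $o,o',A^-,J_0$ and $(e_\alpha)_{\alpha\in J_0}$. Given $\mc F$, let $\f P$, with expectation $\f E$, be the law under which $(e_\alpha)_{\alpha\notin J_0}$ are independent and uniform on $\vec E(A^-)$. Under $\f P$, each endpoint takes any given value with probability at most $2/N$. Let $\mc D$ be the event that every $e_\alpha$ with $\alpha\notin J_0$ is vertex-disjoint from all other $e_\beta$. Then $\f P(\mc D^c)\leq Cd^2/N$.

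\begin{lemma}\label{lem:cavity}
For a slowly varying law, the conditional law of $(e_\alpha)_{\alpha\notin J_0}$ given $\mc F$ has density $(1+O(d^{-2}))\f1_{\mc D}$ with respect to $\f P$. Moreover, for fixed $r\geq1$, the event $|J_0|\geq2r-1$ has probability at most $C_r(d^3/N)^r$.
\end{lemma}

\begin{proof}
By the definition of $J_0$, the actual tuple lies in $\mc D$, and the graph $A^--\sum_{\alpha\in J_0}\Delta_{a_\alpha b_\alpha}$ is simple. Conversely, take any tuple in $\mc D$. Remove all $e_\alpha$ from $A^-$, and add the edges $oo'$, $oa_\alpha$ and $o'b_\alpha$. The result is a simple $d$-regular graph with the same data $\mc F$. Two graphs obtained in this way differ in at most $12d$ entries, and the first claim follows.

Any fixed set of $r$ edges is present with probability at most $(4d/N)^r$. Indeed, in a graph containing the set, one of its edges can be removed by at least $Nd/2$ switchings that keep the other $r-1$. Each resulting graph arises in at most $d^2$ ways, and the weights differ by a factor of at most $2$. The bound follows by induction on $r$.

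Each common neighbour of $o$ and $o'$ puts at most two indices into $J_0$. So if $|J_0|\geq2r-1$, then $o$ and $o'$ are joined by $r$ internally disjoint paths of length two or three. By a union bound, this has probability at most $C_r\frac{N^2}{Nd}\frac dN(\frac{d^2}N+\frac{d^3}N)^r$.
\end{proof}

Let $Z_*$ denote $Z_{(o,o')}$ computed in $A$. In the next two lemmas, $\mc G$ and $Z_e$ refer to $A^-$. Let $U(J)$ be the set of endpoints of the $e_\alpha$ with $\alpha\in J$. On $\mc D$, let $X$ be the block of $\mc G$ on $U(\qq{1,d-1})$, and let $V:=(d-1)^{-1/2}\sum_\alpha\Delta_{a_\alpha b_\alpha}$. Then $\mathsf T(X)$ is a block of the resolvent of the graph $A$ with $o,o'$ removed. The Schur complement formula gives
\begin{equation}\label{e:schur}
Z_*=-(z+\Sigma)^{-1}\,,\qquad\Sigma:=Q^*\mathsf T(X)Q\,,\qquad Q:=\frac1{\sqrt{d-1}}\Bigl(\sum_\alpha\f e_{a_\alpha},\ \sum_\alpha\f e_{b_\alpha}\Bigr)\,.
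\end{equation}
The first lemma says that a few exceptional edges cannot make $Z_*$ large.

\begin{lemma}\label{lem:bounded}
There is $C_*\geq1$, depending only on $\kappa$, such that for fixed $r$ and $d\geq d_0(r)$ the following holds. If $|J_0|\leq2r$ and $\Lambda^-\leq2\tau$, then $\f P(\mc D\cap\{\|Z_*\|>C_*\})\leq C_rL^{-r/5}$.
\end{lemma}

\begin{proof}
Since $\|Z_*\|\leq1/\eta$, we may assume $\eta\leq1$. Then $\im m\geq2c_0$ for a constant $c_0>0$. Say that an edge $e$ is \emph{free of} a vertex set $U$ if
\[
|Z_e-m|\leq c_0\qquad\text{and}\qquad\bigl\|(\im\mc G_U)^{-1/2}\,\mc G_{Ue}\,(\im\mc G_e)^{-1/2}\bigr\|\leq\frac1{2d}\,.
\]
The norm is the supremum of $|\f u^*\mc G\f v|$ over vectors supported in $U$ and $e$, respectively, that are normalized for the quadratic form $\im\mc G$. It therefore increases with $U$.

The first condition implies $\im Z_e\geq c_0$ and $\mc G_e=Z_e+O(d^{-1/2})$, so that $\im\mc G_e\geq c_0/2$. The Ward identity gives $\sum_x\|(\im\mc G_U)^{-1/2}\mc G_{Ux}\|^2=|U|/\eta$. By Markov's inequality, a uniform edge fails to be free of a given set of at most $2d$ vertices with probability at most $C\Lambda^-+Cd^3/L\leq C\tau$.

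Start from $J=J_0$. As long as there are distinct $\alpha,\beta\notin J$ such that $e_\alpha$ is not free of $U(J\cup\{\beta\})$, add such a pair to $J$. For a prescribed sequence of $r$ pairs, we expose the edges in the order $\beta_1,\alpha_1,\beta_2,\alpha_2,\dots$, and find that it is a possible run with probability at most $(C\tau)^r$. So the procedure stops after fewer than $r$ steps, except with probability $(Cd^2\tau)^r\leq C_rL^{-r/5}$.

Suppose that it does, and that $\mc D$ holds. Then $|J|\leq4r$, and each $e_\alpha$ with $\alpha\notin J$ is free of $U(J)$ and of each other $e_\beta$. Let $D$ be the block diagonal part of $X$ for the partition into $U(J)$ and the $e_\alpha$, $\alpha\notin J$. There are at most $d$ blocks, so
\[
\bigl\|(\im D)^{-1/2}(X-D)(\im D)^{-1/2}\bigr\|\leq\tfrac12\,.
\]
Hence $D+\zeta(X-D)\in\mathfrak H$ for $|\zeta|<2$. For a unit vector $\f v\in\R^2$, the function
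\[
\zeta\longmapsto\im\f v^*Q^*\,\mathsf T\bigl(D+\zeta(X-D)\bigr)Q\f v
\]
is positive and harmonic on this disc. The matrix $V$ is block diagonal too, so $\mathsf T(D)$ is block diagonal with blocks $Z_{e_\alpha}$ for $\alpha\notin J$. The value at $\zeta=0$ is thus at least $c_0(d-1-4r)/(d-1)\geq c_0/2$. By Harnack's inequality the value at $\zeta=1$ is at least $c_0/6$. Therefore $\im\Sigma\geq c_0/6$ and $\|Z_*\|\leq6/c_0$.
\end{proof}

\begin{lemma}\label{lem:recursion}
If $J_0=\emptyset$ and $\Lambda^-\leq2\tau$, then
\[
\f E[\varphi(Z_*)\f1_{\mc D}]\leq C|\mu^-|^2+C\tau/d\,,\qquad\f E[\theta(Z_*)\f1_{\mc D}]=m^2\mu^-+O(d\tau)\,.
\]
\end{lemma}

\begin{proof}
Let $\bar\theta:=\frac1{d-1}\sum_\alpha\theta(Z_{e_\alpha})$. By independence,
\begin{equation}\label{e:thetabar}
\f E\bar\theta=\mu^-\,,\qquad\f E|\bar\theta|^2\leq|\mu^-|^2+C\tau/d\leq C\tau\,.
\end{equation}
The event $\mc A_1:=\{\max_\alpha|Z_{e_\alpha}-m|\leq d\}$ fails with probability at most $2\tau/d$.

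Let $\mc G^{\alpha}$ be the resolvent of $A^-$ with the edge $e_\alpha$ removed. Let $R$ be the block matrix with $R_{\alpha\alpha}:=0$ and $R_{\alpha\beta}:=\mc G^{\alpha}_{e_\alpha e_\beta}$. Averaging over $e_\beta$ and using the Ward identity for $\mc G^{\alpha}$, we get $\f E[|R_{\alpha\beta}|^2\f1_{\mc A_1}]\leq Cd/L$. So $\mc A_2:=\{\|R\|\leq\tau\}$ satisfies $\f P(\mc A_1\setminus\mc A_2)\leq Cd^3\tau^2\leq\tau/d$. By Lemma~\ref{lem:bounded}, the event $\mc A_3:=\mc D\cap\{\|Z_*\|\leq C_*\}$ fails with probability at most $Cd^2/L$. Hence $\mc A:=\mc A_1\cap\mc A_2\cap\mc A_3$ fails with probability at most $C\tau/d$.

On $\mc A$, let $D:=\bigoplus_\alpha\mc G_{e_\alpha}$, so that $\mathsf T(D)=\bigoplus_\alpha Z_{e_\alpha}$. The resolvent identity gives $R=(1+\mathsf T(D)V)(X-D)$. By \eqref{e:T},
\[
\mathsf T(X)-\mathsf T(D)=R\,(1+V\mathsf T(X))\,,
\]
and so $\|\mathsf T(X)-\mathsf T(D)\|\leq Cd\tau$. Thus $\Sigma-m=\bar\theta+O(d\tau)$. From \eqref{e:schur} and $m=-(z+m)^{-1}$ we get $Z_*-m=mZ_*(\Sigma-m)$. Since $\|Z_*\|\leq C_*$, it follows that on $\mc A$
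\[
\varphi(Z_*)\leq C|\bar\theta|^2+Cd^2\tau^2\,,\qquad\theta(Z_*)=m^2\bar\theta+O(d\tau+|\bar\theta|^2)\,.
\]
We take expectations and use \eqref{e:thetabar}. Off $\mc A$ we use $|\theta|,|\bar\theta|\leq d$, together with $\varphi(Z_*)\leq C$ on $\mc A_3$ and $\varphi\leq d^2$ elsewhere.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:large}}
\begin{lemma}\label{lem:Lambda}
For an admissible law and every fixed $K$, we have $\P(\Lambda>\tau)\leq C_KL^{-K}$.
\end{lemma}

\begin{proof}
We first show that $\Lambda$ avoids the value $\tau$, in the sense that
\begin{equation}\label{e:forbidden}
\P(|\Lambda-\tau|\leq L^{-1/2})\leq\exp(-L^{1/8})\,.
\end{equation}
Suppose not. Let $\tilde\P$ be the law with weight $w\exp(-L^{1/2}|\Lambda-\tau|)$. It is slowly varying by Lemma~\ref{lem:stab}, and
\begin{equation}\label{e:conc}
\tilde\P(|\Lambda-\tau|>\tau/2)\leq\exp\bigl(1+L^{1/8}-L^{1/4}/2\bigr)\leq1/L\,.
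\end{equation}
By Lemmas~\ref{lem:stab}--\ref{lem:cavity}, the hypotheses of Lemma~\ref{lem:recursion} hold with $\tilde\P$-probability $1-O(d^3/L)$, and $\mu=\mu^-+O(d^3/L)$ always. Since $(o,o')$ is a uniform edge of $A$, conditioning on $\mc F$ gives
\begin{align*}
\tilde\E\Lambda&=\tilde\E\varphi(Z_*)\leq C\,\tilde\E|\mu|^2+C\tau/d\,,\\
\tilde\E|\mu|^2&=\tilde\E\tr\bigl(\mu^*\theta(Z_*)\bigr)=m^2\,\tilde\E|\mu|^2+O\bigl(d\tau^{3/2}+d^{-2}\tau+d^5/L\bigr)\,.
\end{align*}
The error $d^{-2}\tau$ comes from the density in Lemma~\ref{lem:cavity}, because $|\mu^-|\,\f E[|\theta(Z_*)|\f1_{\mc D}]\leq C\tau$. All three errors are $O(\tau/d)$. Since $|1-m^2|\geq c$, we get $\tilde\E|\mu|^2\leq C\tau/d$, and then $\tilde\E\Lambda\leq C\tau/d$. This contradicts \eqref{e:conc}, and \eqref{e:forbidden} follows.

Now let $\eta$ vary. Since $\eta\|\partial_\eta Z_e\|\leq\|\im Z_e\|$, the function $\Lambda-\tau$ is $Cd^2$-Lipschitz in $\log\eta$. At $\eta=N$ we have $\Lambda\leq CN^{-2}<\tau$. So if $\Lambda>\tau$ at $\eta$, then $\Lambda=\tau$ at some point of $[\eta,N]$. In each interval $[2^j\eta,2^{j+1}\eta]\cap[\eta,N]$ choose $\lceil L_j\rceil$ equally spaced points, where $L_j:=N(2^j\eta\wedge1)$. The event in \eqref{e:forbidden} must then occur at one of these points. Its total probability is at most $\sum_j2L_j\exp(-L_j^{1/8})\leq C_KL^{-K}$, where we used that only $O(\log N)$ terms have $L_j=N$.
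\end{proof}

Let $\mc G$ again denote the resolvent of $A$. Lemmas~\ref{lem:stab}--\ref{lem:bounded} and \ref{lem:Lambda} show that $\P(\|Z_*\|>C_*)\leq C_KL^{-K}$ for $d\geq d_0(K)$. If $\|Z_*\|\leq C_*$, then restoring the edge $oo'$ gives $\|\mc G_{\{o,o'\}}\|\leq2C_*$. By \eqref{e:mono} with $\eta'=t\eta$, we get for all $t\geq1$ and $\eta\geq d^{50}/N$
\[
\P\Bigl(\max_{x,y\in\{o,o'\}}|\mc G_{xy}(z)|>2C_*t\Bigr)\leq C_Kt^{-K}\,,
\]
the event being empty if $t\eta\geq1$. So $\mc G_{oo}$ and $\mc G_{oo'}$ have bounded moments of every fixed order.

Next, let $x,y$ be independent uniform vertices. The Ward identity gives $\E|\mc G_{xy}(E+\ii\eta')|^2\leq C/(N\eta')$. Using \eqref{e:log} with $\eta'=\mathrm e^t\eta$, and the inequalities of Minkowski and Markov, we find
\[
\P\bigl(|\mc G_{xy}(z)|>1+t^2\bigr)\leq C\mathrm e^{-t}+C_Kt^{-K}\,.
\]
So $\mc G_{xy}$ has bounded moments too. By invariance under relabelling, we may take $i$ to be uniform. Then any two entries of $S$ form a uniform edge or an independent uniform pair. Finally, with $\rho:=\sqrt{1-d/N}$,
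\[
G(z)=\rho\,\mc G(\rho z)-\frac{\f e\f e^*}{d/q-z}\,,
\]
and $\|s\|_r\leq\|G_{ii}\|_r$. The proposition follows.\qed

\section{The local law}\label{sec:local}

In this section we prove Proposition~\ref{prop:local}. We assume $1/N\leq\eta\leq1$ and set $\delta:=(\frac1{N\eta}+\frac1q)^{1/3}$.

\begin{lemma}\label{lem:improve}
Let $1\leq\Phi\leq d^{1/24}$ be deterministic. If $\Gamma(z)\prec\Phi$, then $s-m\prec\Phi^3\delta$ and $G_{ii}\prec1+\Phi^4\delta$.
\end{lemma}

\begin{proof}
Let $D:=P_{ii}+(z+s)G_{ii}$. We have $\sum_jH_{ij}G_{ij}=P_{ii}+zG_{ii}$ and $\partial_{ij}G=-G\Delta_{ij}G$. For $F_j=G_{ij}\Psi$ and $\mc U=\mc M$, formula \eqref{e:ibp} therefore reads
\begin{equation}\label{e:loop}
\E[D\Psi]=-\frac1N\E[(G^2)_{ii}\Psi]+\frac1N\sum_j\E[G_{ij}\partial_{ij}\Psi]+O\Bigl(d^{-1/2}\E\bigl[\Xi\avg{\Theta^2}^{1/2}\bigr]+d^{-K}\Bigr)\,.
\end{equation}
We take $\Psi=D^{r-1}\bar D^r$ with $r\geq2$ fixed, and check the hypotheses of Proposition~\ref{prop:ibp}.

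The Ward identity gives $|(G^2)_{xy}|/N\leq\Gamma/(N\eta)$ for $x,y\in S$. Hence derivatives of order $l\leq2$ in directions from $\mc X_S$ are $O(\Gamma^{l+1})$ for $G_{xy}$ and $s$, and $O(\Gamma^{l+2})$ for $D$. This gives (a). With high probability $\Gamma\leq d^{1/4}$. On that event the resolvent identity shows that $\Gamma$ at most doubles from $H$ to $H'=H-tX/q$, so that $|D(H')|\leq|D|+C\Gamma^3/q\leq C\Gamma^2$. Thus (b) holds with
\[
\Theta=C\Gamma^7\bigl(|D|+\Gamma^3/q\bigr)^{2r-3}\,.
\]

Next, $\partial_{ij}D=-2(z+s)G_{ii}G_{ij}-2N^{-1}G_{ii}(G^2)_{ij}$. Since $\sum_j|G_{ij}|^2\leq\Gamma/\eta$ and $\sum_j|(G^2)_{ij}|^2\leq\Gamma/\eta^3$, the first two terms on the right-hand side of \eqref{e:loop} are at most $C(N\eta)^{-1}\E[\Gamma^5|D|^{2r-3}]$. By H\"older's inequality, for any $\varepsilon>0$,
\[
\|D\|_{2r}^{2r}\leq d^\varepsilon\Phi^7\delta^3\bigl(\|D\|_{2r}+\Phi^3/q\bigr)^{2r-3}+Cd^{-K}\,.
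\]
Hence $D\prec\Phi^3\delta$. Averaging over $i$, we obtain
\[
(s-m)(s-1/m)=1+zs+s^2\prec\Phi^3\delta\,.
\]
Since $\im s>0$ and $\im(1/m)=-\eta-\im m\leq-c$, the first claim follows. The second follows from the identity $G_{ii}=m(P_{ii}-D+(s-m)G_{ii})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\eta_0:=1\wedge(d^{100}/N)$. At $\eta_0$ we have $\Gamma\prec1$, trivially if $\eta_0=1$ and by Proposition~\ref{prop:large} otherwise. Fix $\varepsilon\in(0,1/24)$, and suppose that $\Gamma\prec1$ at some $\eta_1\leq\eta_0$. Consider the $\eta\in[d^{-\varepsilon}\eta_1,\eta_1]$ with $N\eta\geq d^{12\varepsilon}$. For these, \eqref{e:mono} gives $\Gamma\prec d^\varepsilon$, and Lemma~\ref{lem:improve} gives $G_{ii}\prec1$. For each $x\in S$, the entry $G_{xx}$ has the law of $G_{ii}$. So \eqref{e:log} improves the bound to $\Gamma\prec1$.

After at most $\lceil100/\varepsilon\rceil$ such steps, we have $\Gamma\prec1$ for $d^{12\varepsilon}/N\leq\eta\leq\eta_0$. By \eqref{e:mono}, $\Gamma\prec d^{12\varepsilon}$ down to $\eta=1/N$. Since $\varepsilon$ was arbitrary, $\Gamma\prec1$ in the whole range. Lemma~\ref{lem:improve} with $\Phi=1$ gives the bound on $s-m$.

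Finally, let $\eta=1/N$ and $Q:=1+zs+s^2$. We use \eqref{e:loop} with $\Psi=Q^{r-1}\bar Q^r$ and $\Theta=C\Gamma^C$, so that the error term is $o(1)$, and we average over $i$. We have
\[
N^{-2}|\tr G^2|\leq\im s\,,\qquad N^{-2}\sum_{i,j}|G_{ij}||\partial_{ij}s|\leq2\im s\,.
\]
Hence $\E|Q|^{2r}\leq C_r\E(1+|s|)^{4r-1}$. Since $|Q|\geq|s|^2/2-C$, this implies $\E|s|^{4r}\leq C_r$.
\end{proof}

\section{Dyson Brownian motion in a window}\label{sec:dbm}

\subsection{Proof of Lemma~\ref{lem:regular}}
Let $I\subset[-2n^2,2n^2]$ have integer endpoints and length at least one. Set $v:=|I|^{3/4}$ and $h(x):=\frac1\pi\int_I\frac{v\,\dd u}{(x-u)^2+v^2}$. By Proposition~\ref{prop:local},
\[
\sum_ah(x_a)=\frac1\pi\int_I\im s\Bigl(E+\frac{u+\ii v}N\Bigr)\dd u=\varrho|I|+O_\prec(|I|^{3/4})\,.
\]
Moreover,
\[
|h(x)-\f1_I(x)|\leq Cv\sum_{u\in\partial I}\ \sum_{j\geq0:\,2^jv\leq2|I|}\frac{2^jv}{(x-u)^2+(2^jv)^2}\,.
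\]
The sum of the right-hand side over $x=x_a$ is $O_\prec(v)$, because $\im s\prec1$. We take a union bound over the $O(n^4)$ intervals, and compare a general interval with integer ones. With high probability, \eqref{e:R1} then holds on $[-n^2-1,n^2+1]$ with $n^{\sigma/2}$ in place of $n^\sigma$. Likewise, \eqref{e:R2} holds with $n^{-3/10}$ in place of $n^{-1/4}$.

A perturbation of rank two changes the counts by $O(1)$ and the sum in \eqref{e:R2} by $O(1/n)$. So \eqref{e:R1}--\eqref{e:R2} hold in a neighbourhood of the perturbed matrix.\qed

\subsection{The evolved observable}
Let $\mc V:=\mc U_E\cap\Omega_\ell$, an open subset of $\mc M$, and set
\[
\mc I:=\qq{\ell-n,\ell+n}\,,\qquad\nu:=2n+1\,.
\]
On $\mc U_E$, \eqref{e:sbp} gives $\mc N(E)=\#\{a:x_a>0\}+O(n^{3/4+\sigma})$. By \eqref{e:R1}, on $\mc V$ the labels $\ell+j$ with $|j|\leq n+1$ exist, and
\begin{equation}\label{e:loc}
x_{\ell+j}=-j/\varrho+O(n^{3/4+\sigma})\,.
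\end{equation}
Since $1/\varrho\geq\pi$, every $x_a\in[-3n,3n]$ has its label in $\mc I$. Define
\[
y_a:=\psi(x_a)\,,\qquad Y:=\diag(y_a)_{a\in\mc I}\,.
\]

We regard $\Upsilon$ as a function of a real symmetric $\mc I\times\mc I$ matrix, by labelling its eigenvalues decreasingly by $\mc I$ and inserting them in \eqref{e:obs}. On $\mc V$, the value $\Upsilon(Y)$ is the original observable. At a matrix with simple eigenvalues $\zeta_a$ and normalized eigenvectors $\f v_a$, we have
\begin{equation}\label{e:grad}
\nabla\Upsilon=\sum_a\Upsilon_a\f v_a\f v_a^*\,,\qquad\sum_a|\Upsilon_a|\leq Cn^\sigma\,,
\end{equation}
where $\Upsilon_a:=\partial\Upsilon/\partial\zeta_a$. The bound is clear for the first observable. For the second, $h:=h_0^{100}$ satisfies $|h'|\leq Ch^{1-\sigma}$, so that $\sum_a|h'(\varrho\zeta_a)|\leq C\nu^\sigma(\sum_ah(\varrho\zeta_a))^{1-\sigma}$. In particular, $\Upsilon$ is $Cn^\sigma$-Lipschitz in the operator norm.

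Let $W$ be an $\mc I\times\mc I$ GOE matrix with $\E W_{ab}^2=1+\delta_{ab}$. For $n^{-2}\leq T\leq n^{1/8}$ we define
\[
g_T(Y):=\E_W\Upsilon(Y+\sqrt TW)\,,\qquad F_T(H):=\chi_\ell\,g_T(Y)\quad\text{on }\mc V\,,
\]
and $F_T:=0$ on $\mc U_E\setminus\mc V$.

\begin{lemma}\label{lem:smooth}
The function $F_T$ is smooth on $\mc U_E$. Let $X_1,X_2,X_3$ be real symmetric matrices supported on $S\times S$ with entries bounded by $2$. Then on $\mc U_E$, for $r\leq3$,
\[
|\partial_{PX_1P}\cdots\partial_{PX_rP}F_T|\leq n^{C_2}\,\Gamma(E+\ii/N)^r\,,
\]
where $C_2$ is an absolute constant.
\end{lemma}

\begin{proof}
Since $F_T$ vanishes near $\mc U_E\setminus\mc V$, we may assume $H\in\mc V$. For $t\in\C^3$, let $K_t:=N(H+\sum_lt_lPX_lP-E)$, acting on $\f e^\perp$, and let $R_t(\zeta):=(K_t-\zeta)^{-1}P$. Write $\Gamma\equiv\Gamma(E+\ii/N)$, and note that $R_0(\ii)=G(E+\ii/N)/N$.

By \eqref{e:R1}, there is a circle $\mc C$ centred at $0$, with radius in $[2n,3n]$, at distance at least $c$ from all $x_a$. For $\zeta\in\mc C$ we have $|x_a-\ii|\leq Cn|x_a-\zeta|$. Hence, for $x,y\in S$,
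\[
\|R_0(\zeta)\f e_x\|^2\leq Cn^2\|R_0(\ii)\f e_x\|^2\leq Cn^2\Gamma/N\,,\qquad|R_0(\zeta)_{xy}|\leq Cn^2\Gamma/N\,.
\]
The second bound follows from the first and $R_0(\zeta)=R_0(\ii)+(\zeta-\ii)R_0(\zeta)R_0(\ii)$. For $|t|\leq n^{-5}/\Gamma$ the resolvent series thus converges, and $\|R_t-R_0\|\leq Cn^{-3}$ on $\mc C$. So the Riesz projection $\Pi_t$ of $K_t$ for $\mc C$ is holomorphic in $t$, with $\|\Pi_t-\Pi_0\|\leq1/2$ and $\|K_t\Pi_t\|\leq Cn$.

Let the columns of $U$ be a real orthonormal basis of the range of $\Pi_0$, and set
\[
M_t:=(U^*\Pi_tU)^{-1/2}\,U^*K_t\Pi_tU\,(U^*\Pi_tU)^{-1/2}\,.
\]
This matrix is holomorphic in $t$ and has norm $O(n)$. By Cauchy's estimate, its derivatives of order $r$ at $0$ are $O(n(n^5\Gamma)^r)$. For real $t$ it is real symmetric, and its eigenvalues are those of $K_t$ inside $\mc C$. Hence, for small real $t$, the matrix $Y$ is orthogonally equivalent to the direct sum of $\psi(M_t)$ and a constant diagonal matrix. Also, $\mc N(E)$ equals $\frac1{2n}\tr\psi(M_t)$ plus a constant.

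By Fourier inversion for $\psi'$, the map $M\mapsto\psi(M)$ has bounded derivatives of each positive order. The function $g_T$ is orthogonally invariant. It is a Gaussian convolution of a bounded function, so its derivatives of order $r$ are $O(T^{-r/2})$ in directions of unit Hilbert--Schmidt norm. The claim follows from the chain rule.
\end{proof}

\subsection{Comparison of generators}
Define on $\mc M$ the operator
\[
\mc L:=\frac1{4N^2}\sum_{i,j}\partial_{ij}^2-\frac1{4N}\sum_{i,j}H_{ij}\partial_{ij}\,.
\]
Up to a factor $1/N$, this is the generator of the constrained Dyson Brownian motion of \cite{BHKY}. Let $f$ be a function of $(x_a)$, with partial derivatives $f_a$ and $f_{aa}$. At a simple spectrum, second-order perturbation theory gives Dyson's formula
\begin{equation}\label{e:dyson}
\mc Lf=\sum_af_{aa}+\sum_{a<b}\frac{f_a-f_b}{x_a-x_b}-\frac12\sum_a\lambda_af_a\,.
\end{equation}
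The next lemma is deterministic. It says that the force exerted by the eigenvalues outside the window cancels the drift.

\begin{lemma}\label{lem:gen}
On $\mc V$ we have $|\mc LF_T-\partial_TF_T|\leq Cn^{2\sigma-1/4}$.
\end{lemma}

\begin{proof}
By continuity we may assume that the $x_a$ are distinct. Let $f(x):=g_T(Y)$. By orthogonal invariance, $\nabla g_T(Y)$ is diagonal; call its entries $g_a$. Set $h_{ab}:=\partial_{\Delta_{ab}}(\nabla g_T)_{ab}(Y)$. With $\nabla\Upsilon$ evaluated at $Y+\sqrt TW$, Gaussian integration by parts gives
\begin{equation}\label{e:gh}
g_a=\E_W(\nabla\Upsilon)_{aa}\,,\qquad h_{ab}=T^{-1/2}\,\E_W[W_{ab}(\nabla\Upsilon)_{ab}]\,,\qquad\partial_Tf=\frac12\sum_{a,b\in\mc I}h_{ab}\,.
\end{equation}
The gradient of $g_T$ commutes with its argument. Differentiating this relation in the direction $\Delta_{ab}$ gives $g_a-g_b=h_{ab}(y_a-y_b)$. Writing $\psi_a':=\psi'(x_a)$, we have for $a\in\mc I$
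\[
f_a=g_a\psi_a'\,,\qquad f_{aa}=\tfrac12h_{aa}(\psi_a')^2+g_a\psi''(x_a)\,,
\]
while $f_a=0$ for $a\notin\mc I$.

\paragraph{Step 1: reduction to a force}
Call $a\in\mc I$ \emph{inner} if $|x_a|\leq n/4$, and \emph{outer} otherwise. A pair $a<b$ in $\mc I$ contributes
\[
\frac{g_a\psi_a'-g_b\psi_b'}{x_a-x_b}-h_{ab}
\]
to $\mc Lf-\partial_Tf$. This vanishes if $|x_a|,|x_b|\leq n/2$. If one index, say $a$, is inner and $|x_b|>n/2$, it equals
\[
g_a\Bigl(\frac1{x_a-x_b}-\frac1{x_a-y_b}\Bigr)+O(|g_b|/n)\,.
\]
If both are outer, it equals $c_{ab}h_{ab}+O((|g_a|+|g_b|)/n)$, where
\[
c_{ab}:=\frac{y_a-y_b}{x_a-x_b}\,\frac{\psi_a'+\psi_b'}2-1=O(1)\,.
\]
The diagonal term $f_{aa}-\frac12h_{aa}$ vanishes for inner $a$. For outer $a$ it is $\frac12c_{aa}h_{aa}+O(|g_a|/n)$, with $c_{aa}:=(\psi_a')^2-1$. Finally, \eqref{e:R2} gives $\sum_bn/(x_b^2+n^2)\leq C$. Comparing $1/(x_b-x)$ with $1/(x_b-\ii n)$, we deduce
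\begin{equation}\label{e:far}
\sum_{b\notin\mc I}\frac1{x-x_b}=O(1)\qquad\text{for }|x|\leq n\,.
\end{equation}
Altogether,
\begin{equation}\label{e:diff}
\mc Lf-\partial_Tf=\sum_{a\text{ inner}}g_a\Phi(x_a)+\frac12\sum_{a,b\text{ outer}}c_{ab}h_{ab}+O\Bigl(\sum_{a\text{ outer}}|g_a|\Bigr)\,,
\end{equation}
where
\[
\Phi(x):=\sum_{b:|x_b|>n/2}\Bigl(\frac1{x-x_b}-\frac{\f1(b\in\mc I)}{x-y_b}\Bigr)-\frac12\Bigl(E+\frac xN\Bigr)\,.
\]

\paragraph{Step 2: the force is small}
Since $\re m(E+\ii0)=-E/2$, \eqref{e:R2} gives
\[
\Phi(0)=\sum_b\Bigl(\frac{x_b}{x_b^2+n^2}-\frac{\f1(|x_b|>n/2)}{x_b}\Bigr)+\sum_{b\in\mc I}\frac{\f1(|x_b|>n/2)}{\psi(x_b)}+O(n^{-1/4})\,.
\]
In the first sum, the terms with $|x_b|>n^2$ contribute at most $\sum_b(x_b^2+n^2)^{-1}\leq C/n$. In the second, by \eqref{e:loc} and \eqref{e:R1}, we may replace the condition $b\in\mc I$ by $|x_b|\leq n/\varrho$ at a cost $O(n^{\sigma-1/4})$. Both summands are then odd functions of $x_b$ supported in $[-n^2,n^2]$, and \eqref{e:sbp} bounds both sums by $Cn^{\sigma-1/4}$. Moreover, $|\Phi'|\leq C/n$ on $[-n/4,n/4]$. Hence
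\begin{equation}\label{e:force}
|\Phi(x)|\leq Cn^{\sigma-1/4}+C|x|/n\qquad\text{for }|x|\leq n/4\,.
\end{equation}

\paragraph{Step 3: localization of the gradient}
Let $\omega:=\sqrt T\|W\|$, and let $(\zeta_a,\f v_a)$ be an eigenpair of $Y+\sqrt TW$ with $\Upsilon_a\neq0$. Then $|\zeta_a|\leq Cn^{3/4+\sigma}+\omega$. For the first observable this follows from \eqref{e:loc} and Weyl's inequality, and for the second from the compact support of $h_0$. The eigenvalue equation gives $\|(Y-\zeta_a)\f v_a\|\leq\omega$. Therefore
\[
\sum_b|y_b|\,v_a(b)^2\leq Cn^{3/4+\sigma}+2\omega\,,\qquad\sum_{b\text{ outer}}v_a(b)^2\leq C\omega^2/n^2\,.
\]
The second bound is trivial if $\omega>n/16$, and otherwise follows from $|y_b-\zeta_a|\geq n/8$.

The matrix $W':=(c_{ab}W_{ab})_{a,b\text{ outer}}$ is symmetric, and its entries on and above the diagonal are independent centred Gaussians of bounded variance. So $\|W\|$ and $\|W'\|$ are $O(\sqrt n)$ in every $L^r$. From \eqref{e:grad}, \eqref{e:gh} and \eqref{e:force} we obtain
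\begin{gather*}
\sum_{a\text{ inner}}|g_a\Phi(x_a)|\leq Cn^\sigma\bigl(n^{\sigma-1/4}+\sqrt{T/n}\bigr)\,,\qquad\sum_{a\text{ outer}}|g_a|\leq Cn^\sigma\,T/n\,,\\
\Bigl|\sum_{a,b\text{ outer}}c_{ab}h_{ab}\Bigr|\leq Cn^{\sigma-2}\,T^{-1/2}\,\E_W\bigl[\|W'\|\omega^2\bigr]\leq Cn^\sigma\sqrt{T/n}\,.
\end{gather*}
Thus \eqref{e:diff} is $O(n^{2\sigma-1/4})$.

\paragraph{Step 4: the cutoff}
We have $\mc L(\chi_\ell f)=\chi_\ell\mc Lf+f\mc L\chi_\ell+2\sum_a(\chi_\ell)_af_a$, and
\[
(\chi_\ell)_a=\tfrac12n^{-3/2}\,\chi'\bigl((\mc N-\ell)/\sqrt n\bigr)\,\psi_a'\,.
\]
The cross term is therefore $O(n^{\sigma-3/2})$. In \eqref{e:dyson} for $\chi_\ell$, each second derivative and each pair in $\mc I$ contributes $O(n^{-5/2})$. By \eqref{e:far}, the remaining terms contribute $O(n^{-1/2})$ in total. So $\mc L\chi_\ell=O(n^{-1/2})$, and the proof is complete.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:window}}\label{sec:end}
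We use the following special cases of \cite[Theorem 2.5]{LY} and \cite[Theorem 2.2]{LSY}.

\begin{theorem}[Landon--Yau; Landon--Sosoe--Yau]\label{thm:LY}
Let $V$ be a deterministic real diagonal $\nu\times\nu$ matrix with $\|V\|\leq1$. Suppose that $m_V(\zeta):=\nu^{-1}\tr(V-\zeta)^{-1}$ satisfies
\[
c\leq\im m_V(\zeta)\leq C\qquad\text{for }|\re\zeta|\leq\nu^{-1/5}\,,\quad\nu^{-9/10}\leq\im\zeta\leq10\,.
\]
Let $t$ be of order $\nu^{-7/8}$, and let $\rho_t$ be the density of the free convolution of the empirical measure of $V$ with the semicircle law of variance $t$. Then the following hold for the eigenvalues of $V+\sqrt{t/\nu}\,W$ as $\nu\to\infty$, when tested against fixed smooth functions of compact support.
\begin{enumerate}
\item[(i)] If the $\rho_t$-quantile $\gamma$ of a label satisfies $|\gamma|<\nu^{-1/5}/2$, then the gaps at this label, multiplied by $\nu\rho_t(\gamma)$, have asymptotically the joint law of the rescaled GOE gaps at the same label.
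\item[(ii)] The correlation functions at the energy $0$, rescaled by $\nu\rho_t(0)$, converge to those of $\mathrm{Sine}_1$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:relax}
For $T=n^{1/8}$ we have $g_T(Y)=\overline\Upsilon+o(1)$, uniformly on $\mc V$.
\end{lemma}

\begin{proof}
It suffices to consider an arbitrary sequence of matrices in $\mc V$ with $n\to\infty$. Let $V:=Y/\nu$ and $t:=T/\nu$, so that $Y+\sqrt TW=\nu(V+\sqrt{t/\nu}\,W)$. The points $y_a$ and $x_a$ agree in $(-n/2,n/2)$. For $|u|\leq2\nu^{4/5}$ and $\nu^{1/10}\leq v\leq10\nu$, \eqref{e:sbp} therefore gives
\begin{equation}\label{e:mV}
\im m_V\Bigl(\frac{u+\ii v}\nu\Bigr)=\sum_{a\in\mc I}\frac v{(y_a-u)^2+v^2}=\pi\varrho+O\Bigl(\frac{n^\sigma}{v^{1/4}}+\frac vn\Bigr)\,.
\end{equation}
For $v\geq cn$ the sum is of order one, since $|y_a|\leq n$. So Theorem~\ref{thm:LY} applies.

By \cite{Biane}, for every $x\in\R$ there is $x'$ with $|x'-x|\leq\sqrt t$ such that
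\[
\pi t\rho_t(x)=\inf\bigl\{\eta>0:\ t\,\eta^{-1}\im m_V(x'+\ii\eta)\leq1\bigr\}\,.
\]
The function $\eta^{-1}\im m_V(x'+\ii\eta)$ is decreasing in $\eta$. Hence \eqref{e:mV}, with $v$ of order $T$, shows that $\rho_t(x)=\varrho+o(1)$ for $|x|\leq\nu^{-1/5}$. The free convolution moves quantiles by at most $2\sqrt t$. By \eqref{e:loc}, the quantile of the middle label $\ell$ is therefore $O(\nu^{\sigma-1/4})=o(\nu^{-1/5})$.

Now (i) gives the claim for the first observable. Since $\mathrm{Sine}_1$ is determined by its correlation functions, (ii) implies convergence in law, and hence the claim for the second.
\end{proof}

We apply Proposition~\ref{prop:ibp} to the functions $(\partial_{ij}F_T)_j$ on $\mc U_E$. Hypothesis (a) follows from Lemma~\ref{lem:smooth} and Proposition~\ref{prop:local}. With high probability, all matrices $H'$ in (b) lie in $\mc U_E$, by Lemma~\ref{lem:regular}, and satisfy $\Gamma(E+\ii/N)\leq n$, by Proposition~\ref{prop:local} and the resolvent identity. If $H\notin\Omega_\ell$, then $F_T$ vanishes near $H'$. So (b) holds with $\Theta=3n^{C_2+3}\f1(\Omega_\ell)$.

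We now choose $c_1$ so small that $n^{C_2+5}\leq d^{1/2}$. Averaging \eqref{e:ibp} over $i$ and using $\Xi\prec1$, we obtain
\[
\bigl|\E[\f1(H\in\mc U_E)\,\mc LF_T]\bigr|\leq Cn^{-1}\P(\Omega_\ell)+Cd^{-12}\,.
\]
By Lemma~\ref{lem:gen},
\[
\bigl|\partial_T\E[\f1(H\in\mc U_E)\,F_T]\bigr|\leq Cn^{2\sigma-1/4}\P(\Omega_\ell)+Cd^{-12}\,.
\]
We integrate over $T\in[n^{-2},n^{1/8}]$, which gives a total change of at most $Cn^{-1/10}\P(\Omega_\ell)+d^{-11}$. On $\mc V$, we have $g_T(Y)=\Upsilon+O(n^{\sigma-1/2})$ at $T=n^{-2}$ by the Lipschitz bound, and $g_T(Y)=\overline\Upsilon+o(1)$ at $T=n^{1/8}$ by Lemma~\ref{lem:relax}. Since $\chi_\ell\leq C\f1(\Omega_\ell)$ and $H\in\mc U_E$ with high probability, Proposition~\ref{prop:window} follows.\qed

\end{document}
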